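# Positive Lyapunov exponents and the fundamental group of the structure group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected semisimple matrix group. We prove that Hölder or smooth $G$-cocycles with a positive Lyapunov exponent are dense over every aperiodic ergodic system if and only if $\pi_1(G)$ is infinite. In particular, density fails for $SL(2,\mathbb C)$ and $SL(3,\mathbb R)$, which answers a question of Avila in the negative. When $\pi_1(G)$ is infinite, for instance for $Sp(2d,\mathbb R)$, we prove that the exponent is positive on an open and dense set over every ergodic measure of positive entropy of every $C^2$ diffeomorphism. No hyperbolicity, product structure, accessibility or fiber bunching is assumed.

## 1. Introduction

Throughout, $G$ is a closed connected semisimple subgroup of $SL(m,\mathbb C)$, regarded as a real Lie group, with Lie algebra $\mathfrak g$. A *system* $(X,f,\mu)$ is a homeomorphism of a compact metric space together with an ergodic invariant probability measure. It is *aperiodic* if $\mu$ has no atoms. For a continuous map $A:X\to G$ put

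$$A^n(x)=A(f^{n-1}x)\cdots A(x),\qquad L(A)=\lim_{n\to\infty}\frac1n\int\log\|A^n\|\,d\mu .$$

Then $L(A)\ge0$, with equality exactly when all Lyapunov exponents vanish.

For $0<\alpha\le1$, the space $C^\alpha(X,G)$ carries the topology of $\|\cdot\|_\alpha$, the sum of the supremum norm and the Hölder seminorm. On a compact manifold we also use $C^r(X,G)$, $0<r\le\infty$. Subshifts are two-sided, have a finite alphabet, and carry the metric $2^{-\min\{|n|:x_n\ne y_n\}}$. The shift map is denoted $\sigma$.

We study two questions: is $L>0$ on a dense set of cocycles, and is $L>0$ on an open and dense set?

### Previous results

*Density.* Avila [Av] proved density for $SL(2,\mathbb R)$ over every non-periodic base, in all the usual regularity classes. Xu [Xu] extended this to $Sp(2d,\mathbb R)$, $SU(d,d)$ and closely related groups. The case of $SL(d,\mathbb R)$, $d>2$, is recorded as unsolved in [B+]. Wang, Xu and Zhou [WXZ] state the cases $SL(2,\mathbb C)$ and $SL(3,\mathbb R)$ as an open question of Avila, dating from 2015.

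*Open and dense positivity.* Viana [Vi] proved this for $SL(d,\mathbb R)$ and $SL(d,\mathbb C)$ over non-atomic hyperbolic measures with local product structure. Bessa, Bochi, Cambrainha, Matheus, Varandas and Xu [B+] extended his theorem to other semisimple groups.

For partially hyperbolic bases, Avila, Santamaria and Viana [ASV] treated fiber-bunched cocycles over volume-preserving, center-bunched, accessible diffeomorphisms. Poletti [Po] treated fiber-bunched $Sp(2d,\mathbb R)$-cocycles over two further classes, again for measures with a product structure: maps with compact center leaves, and time-one maps of Anosov flows.

### New results

**Theorem A.** *The following are equivalent.*

1. *$\pi_1(G)$ is infinite.*
2. *For every aperiodic system and every $\alpha\in(0,1]$, the set $\{L>0\}$ is dense in $C^\alpha(X,G)$.*
3. *For every aperiodic system on a compact manifold and every $r\in(0,\infty]$, the set $\{L>0\}$ is dense in $C^r(X,G)$.*

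The group $\pi_1(G)$ is infinite exactly when $G$ has a noncompact simple factor of Hermitian type. Examples are $Sp(2d,\mathbb R)$, $SU(p,q)$ with $p,q\ge1$, and $SO_0(2,n)$. It is finite for $SL(d,\mathbb R)$ with $d\ge3$ and for all complex groups.

The negative half of Theorem A holds in the following stronger form.

**Theorem B.** *Suppose that $\pi_1(G)$ is finite.*

*(a) There are an infinite, minimal, uniquely ergodic subshift $X$ and a locally constant $A_*:X\to G$ with the following property. For every $\alpha\in(0,1]$ there are a neighborhood $U$ of $A_*$ in $C^\alpha(X,G)$ and a constant $C$ such that*

$$\|A^n(x)\|\le Cn^C\qquad\text{for all }A\in U,\ x\in X,\ n\ge1 .$$

*(b) Let $f$ be a $C^1$ diffeomorphism of a compact manifold with a transverse homoclinic point. There are a non-atomic ergodic measure, supported on a hyperbolic set, and a $C^\infty$ cocycle such that $L$ vanishes on a $C^r$ neighborhood of this cocycle for every $r>0$.*

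So the hypothesis of local product structure cannot be dropped from Viana's theorem, even for Anosov diffeomorphisms.

For the remaining groups, positive entropy alone gives open and dense positivity.

**Theorem C.** *Suppose that $\pi_1(G)$ is infinite. Let $f$ be a $C^2$ diffeomorphism of a compact manifold $X$, and let $\mu$ be ergodic with $h_\mu(f)>0$. Then for every $r\in(0,\infty]$ the set $\{L>0\}$ contains an open and dense subset of $C^r(X,G)$. The same holds in $C^\alpha(X,G)$ for every ergodic measure of positive entropy on a subshift.*

The measures in [Vi, B+, ASV, Po] have positive entropy. So, for these groups and for ergodic $C^2$ bases, Theorem C contains the open and dense positivity proved there, and it removes the fiber-bunching assumptions. For example, it applies to every ergodic volume-preserving $C^2$ partially hyperbolic diffeomorphism.

We do not recover the infinite-codimension statements of [Vi, B+, ASV]. The measures in Theorem B have zero entropy, and we do not know whether Theorem C holds for $SL(3,\mathbb R)$.

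### Methods and credit

Theorem B uses a substitution whose induced map on tuples of matrices has a normally attracting manifold of fixed points. Cancelling first-order errors by averaging over conjugates, and then iterating, is an idea from quantum control and compilation. See the concatenated decoupling of [KL] and the self-correcting sequences of [BG].

The positive half of Theorem A adapts Avila's regularization argument [Av] and compares the cocycle with one perturbed by independent noise.

Theorem C combines complexification, as in Kotani theory [Ko, Av, Xu], with Viana's non-uniform holonomies [Vi] and Ledrappier's invariance principle [Le]. The new ingredient is a determinant attached to finitely many points of a single stable set. Its nonvanishing forces stable positivity, and can be checked at a complex parameter. The argument needs no periodic orbits and no loops of stable and unstable holonomies.

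## 2. Proof of Theorem B

In this section $\pi_1(G)$ is finite.

### 2.1. An identity in the adjoint representation

**Lemma 1.** *There are $g_1,\dots,g_q\in G$ such that*

$$\sum_{i=1}^q\operatorname{Ad}(g_i)=-\operatorname{Id}_{\mathfrak g}.\tag{1}$$

*Proof.* Let $K$ be a maximal compact subgroup, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. The group $K$ is connected and $\pi_1(K)=\pi_1(G)$ is finite, so $\mathfrak k$ has trivial center. If $Y\in\mathfrak p$ commutes with $\mathfrak k$, then $[Y,\mathfrak p]\subset\mathfrak k$ is Killing-orthogonal to $\mathfrak k$ and hence zero. Then $Y$ is central in $\mathfrak g$, so $Y=0$. Thus $K$ fixes no nonzero vector of $\mathfrak g$, and $\int_K\operatorname{Ad}(k)\,dk=0$.

Let $W$ be the real linear span of $\operatorname{Ad}(K)$, and let $S\subset W$ be the additive semigroup generated by $\operatorname{Ad}(K)$. Every nonzero linear functional on $W$ has mean zero on $\operatorname{Ad}(K)$, so it takes both signs there. This has two consequences.

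First, the convex cone generated by $\operatorname{Ad}(K)$ is $W$. By Carathéodory's theorem and rounding of coefficients, every point of $W$ lies within a fixed distance of $S$.

Second, since $K$ is connected, the tangent spaces of $\operatorname{Ad}(K)$ span $W$. So for some $n$ the sum map $K^n\to W$ is a submersion at some point. Hence $S$ contains a ball, and therefore it contains arbitrarily large balls.

Together these give $S+S=W$. In particular $-\operatorname{Id}\in S$. ∎

For $SL(2,\mathbb C)$ one can take the three quaternion units $\mathbf i,\mathbf j,\mathbf k\in SU(2)$. For $SL(d,\mathbb R)$, $d\ge3$, one can take all signed permutation matrices of determinant one other than the identity.

### 2.2. The substitution

Take the alphabet $\mathcal A=\{a_1,\bar a_1,\dots,a_q,\bar a_q\}$. Words are never reduced: $a_i$ and $\bar a_i$ are simply different letters. For a word $u$ define

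$$T(u)=(a_1u\bar a_1)\cdots(a_qu\bar a_q),\qquad N(u)=T\big(u\,T(\varnothing)\big),\qquad E=N(\varnothing).$$

Define a substitution $\zeta$ by

$$\zeta(a_i)=E\,a_i\,E,\qquad \zeta(\bar a_i)=E\,\bar a_i\,N(a_i\bar a_i)\,E .$$

For $M\in G^{\mathcal A}$ and a word $u=c_1\cdots c_n$, write $M(u)=M(c_1)\cdots M(c_n)$. Put $\|M\|=\max_c\|M(c)\|$. Define a map $\Phi:G^{\mathcal A}\to G^{\mathcal A}$ and a defect by

$$\Phi(M)(c)=M(\zeta(c)),\qquad \operatorname{def}(M)=\max_i\|M(a_i)M(\bar a_i)-I\| .$$

Let $M_*(a_i)=g_i$ and $M_*(\bar a_i)=g_i^{-1}$.

**Lemma 2.** *There are $r_0,C>0$ such that, whenever $\|M-M_*\|\le r_0$,*

$$\operatorname{def}(\Phi(M))\le\tfrac12\operatorname{def}(M),\qquad \|\Phi(M)-M\|\le C\operatorname{def}(M).$$

*Proof.* Near $M_*$ use coordinates $(h,Y)\in G^q\times\mathfrak g^q$ given by

$$M(a_i)=h_i,\qquad M(\bar a_i)=h_i^{-1}e^{Y_i}.$$

Then $M_*=(g,0)$, and $\operatorname{def}(M)$ is comparable to $|Y|$.

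Call a word *balanced* if it is obtained from the empty word by concatenation and the operations $u\mapsto a_iu\bar a_i$. If $u$ is balanced and $Y=0$, then $M(u)=I$ for every $h$. Hence $\Phi$ fixes every point with $Y=0$. This gives the second inequality.

For balanced $u$, let $\operatorname{lin}(u)$ be the derivative of $M(u)$ with respect to $Y$ at $(g,0)$. It is a $\mathfrak g$-valued linear function of $Y$, and for balanced $u,v$,

$$\operatorname{lin}(uv)=\operatorname{lin}(u)+\operatorname{lin}(v),\qquad \operatorname{lin}(a_iu\bar a_i)=\operatorname{Ad}(g_i)\operatorname{lin}(u)+Y_i .$$

By (1), $\operatorname{lin}(T(u))=-\operatorname{lin}(u)+\sum_iY_i$. Therefore

$$\operatorname{lin}(N(u))=-\operatorname{lin}(u),\qquad \operatorname{lin}(E)=0 .$$

The word

$$\zeta(a_i)\zeta(\bar a_i)=E\,(a_iEE\bar a_i)\,N(a_i\bar a_i)\,E$$

is balanced, and its linear part is $Y_i-Y_i=0$. So its value is a smooth function of $(h,Y)$ which equals $I$ on $\{Y=0\}$ and whose $Y$-derivative vanishes at $(g,0)$. This value is therefore $I+o(|Y|)$ as $M\to M_*$, which gives the first inequality. ∎

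Let $X$ be the set of two-sided sequences all of whose finite subwords occur in some $\zeta^k(c)$. The word $E$ contains every letter, so $\zeta$ is primitive. Hence $X$ is minimal and uniquely ergodic [Qu].

For $x\in X$, let $\zeta(x)\in X$ be the substituted sequence, with $\zeta(x_0)$ starting at position $0$. By compactness, every point of $X$ is a shift of some $\zeta(y)$ with $y\in X$.

**Lemma 3.** *$X$ is infinite, so its invariant measure has no atoms.*

*Proof.* Otherwise $X$ is a single periodic orbit, of least period $p$. Choose $k$ with $|\zeta^{k-1}(E)|\ge p$, and let $u$ be the prefix of $\zeta^{k-1}(E)$ of length $p$. Any two occurrences of $u$ in a point of $X$ are a multiple of $p$ apart. Each $\zeta^k(c)$ begins with $u$ and occurs in $X$ followed by $u$. Hence each $\zeta^k(c)$ is a positive power of $u$.

Let $\chi(v)$ be the number of letters $a_1$ in $v$ minus the number of letters $\bar a_1$. Then $\chi\circ\zeta=\chi$. Taking $c=a_1$ and $c=\bar a_1$ shows that both $1$ and $-1$ are positive multiples of $\chi(u)$, which is impossible. ∎

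### 2.3. Proof of part (a)

Put $B_*(x)=M_*(x_0)$ and $A_*=B_*^{-1}$. For $A$ near $A_*$ put $B=A^{-1}$, so that

$$A^n(x)^{-1}=B(x)B(\sigma x)\cdots B(\sigma^{n-1}x).$$

Since determinants equal one, it suffices to bound these products polynomially when $\eta=\|B-B_*\|_\alpha$ is small.

Define the renormalization

$$\mathcal RB(x)=B(\zeta(x))\,B(\sigma\zeta(x))\cdots B\big(\sigma^{|\zeta(x_0)|-1}\zeta(x)\big),$$

and let

$$\operatorname{var}_n(B)=\sup\{\|B(x)-B(y)\|:x_j=y_j\text{ for }|j|\le n\}.$$

Put $R_0=\|M_*\|+r_0+1$.

The words $\zeta(c)$ have length at least two, and they all have the same first letter and the same last letter. So if $x$ and $y$ agree on $[-n,n]$, then $\zeta(x)$ and $\zeta(y)$ agree on the block $\zeta(x_0)$ and on $2n+1$ further places on each side. Hence there is a constant $C_1$ such that

$$\operatorname{var}_n(\mathcal RB')\le C_1\operatorname{var}_{2n+1}(B')\qquad\text{whenever }\|B'\|_\infty\le R_0.\tag{2}$$

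For each letter $c$ fix $x^c\in X$ with $x^c_0=c$, and define $M_k(c)=\mathcal R^kB(x^c)$. We claim that if $\eta$ is small, then for all $k$,

$$\|M_k-M_*\|\le r_0,\qquad\|\mathcal R^kB\|_\infty\le R_0.\tag{3}$$

This holds for $k=0$. Assume that it holds up to $k$. The constants $C$ below do not depend on $k$ or $B$.

Put $v_j=\operatorname{var}_0(\mathcal R^jB)$. By (2), for $j\le k+1$,

$$v_j\le C_1^j\operatorname{var}_{2^j-1}(B)\le\eta\,C_1^j\,2^{-\alpha2^j}.$$

Hence $\sum_{j\le k+1}v_j\le C\eta$.

The value $\mathcal R^jB(x)$ is within $v_j$ of $M_j(x_0)$. Therefore $\|M_{j+1}-\Phi(M_j)\|\le Cv_j$ for $j\le k$. Writing $d_j=\operatorname{def}(M_j)$, Lemma 2 gives

$$d_{j+1}\le\tfrac12d_j+Cv_j,\qquad\|M_{j+1}-M_j\|\le C(d_j+v_j)\qquad(j\le k).$$

Since $d_0\le C\eta$, summing gives $\sum_{j\le k}d_j\le C\eta$, and then $\|M_{k+1}-M_*\|\le C\eta$. For small $\eta$ this is at most $r_0$, and also $v_{k+1}\le1$. This proves (3) for $k+1$.

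Let $P_k(n)$ be the supremum of the norms of products of at most $n$ consecutive values of $\mathcal R^kB$ along an orbit, the empty product included. Let $\ell=\max_c|\zeta(c)|$. Every orbit segment consists of complete blocks $\zeta(c)$ and at most $2\ell$ other letters. So (3) gives

$$P_k(n)\le R_0^{2\ell}\,P_{k+1}(n/2).$$

Iterating, $P_0(n)\le R_0^{2\ell(1+\log_2n)}$. This proves (a). ∎

### 2.4. Proof of part (b)

The Smale–Birkhoff construction gives an integer $p\ge1$ and a compact set $\Sigma$ with these properties:

- the sets $\Sigma,f\Sigma,\dots,f^{p-1}\Sigma$ are disjoint, and their union is a hyperbolic set;
- there is a Hölder homeomorphism $\pi:\mathcal A^{\mathbb Z}\to\Sigma$ with $f^p\circ\pi=\pi\circ\sigma$.

Let $\nu$ be the invariant measure of $X$, and put $\mu=\frac1p\sum_{j<p}f^j_*\pi_*\nu$. This measure is ergodic and non-atomic.

Since $G$ is connected, there is a smooth $G$-valued map $\hat A$ on the manifold which equals $M_*(c)^{-1}$ on $\pi\{x_0=c\}$ for each letter $c$, and equals $I$ on $f^j\Sigma$ for $0<j<p$.

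For every $r>0$, the map $A\mapsto A^p\circ\pi|_X$ is continuous from $C^r$ to some $C^\alpha(X,G)$, and it sends $\hat A$ to $A_*$. By (a), $L$ vanishes near $\hat A$. ∎

## 3. Tools for groups with infinite fundamental group

From now on $\pi_1(G)$ is infinite.

### 3.1. The bounded domain

The Lie algebra $\mathfrak g$ has a noncompact simple ideal $\mathfrak g_1$ whose maximal compact subalgebra $\mathfrak k_1$ has nontrivial center. This center contains an element $Z$ such that $\operatorname{ad}Z$ has eigenvalues $i,0,-i$ on

$$(\mathfrak g_1)_{\mathbb C}=\mathfrak p^+\oplus(\mathfrak k_1)_{\mathbb C}\oplus\mathfrak p^- .$$

Let $v_0$ span the top exterior power of $\mathfrak p^-$. Let $V$ be the complex span of its $G$-orbit in the corresponding exterior power of $(\mathfrak g_1)_{\mathbb C}$. Since $v_0$ is a highest weight vector, $V$ is irreducible. Also $\dim V\ge2$, and the image of $G$ in $SL(V)$ is unbounded.

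From now on all matrices act on $V$. Let $G_{\mathbb C}\subset SL(V)$ be the group generated by the $e^Y$, $Y\in\mathfrak g_{\mathbb C}$. Define the polynomial map

$$\iota:\mathfrak p^+\to V\setminus\{0\},\qquad\iota(w)=e^wv_0 .$$

We use the Harish-Chandra embedding theorem and Hermann's convexity theorem ([He, Ch. VIII, §7], [Wo]) in the following form.

- The map $w\mapsto[\iota(w)]$ identifies $\mathfrak p^+$ biholomorphically with an open subset of $G_{\mathbb C}[v_0]\subset\mathbb P(V)$.
- Under this identification, the $G$-orbit of $0$ is the open unit ball $D$ of a complex norm on $\mathfrak p^+$.
- For $z\in\mathbb C$, the element $e^{zZ}$ acts on $\mathfrak p^+$ as multiplication by $e^{iz}$.

For $Sp(2d,\mathbb R)$, the domain $D$ is the Siegel disc.

Since $\iota$ is polynomial, the image under $\iota$ of any nonempty open set spans $V$. Since $\overline D$ is compact, there is a constant $C_0$ such that

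$$e^YD\subset(1+C_0|Y|)D\qquad\text{for all small }Y\in\mathfrak g_{\mathbb C}.\tag{4}$$

When $w$ and $Mw$ both lie in $\mathfrak p^+$, define the nonzero scalar $j(M,w)$ by

$$M\iota(w)=j(M,w)\,\iota(Mw).$$

For a bounded stationary sequence $(M_n)$ in $SL(V)$, put

$$\Lambda=\lim_{n\to\infty}\frac1n\,\mathbb E\log\|M_{n-1}\cdots M_0\|\ \ge0 .$$

We write $\Lambda(B)$ when $M_n=B\circ f^n$. For a $G$-valued cocycle, $L(A)=0$ implies $\Lambda(A)=0$, because $V$ lies in an exterior power of the complexified adjoint representation.

**Lemma 4.** *Let $\kappa<1$, and let $\mathcal K\subset G_{\mathbb C}$ be a compact set with $MD\subset\kappa D$ for all $M\in\mathcal K$. Then the limit*

$$w(\mathbf M)=\lim_{n\to\infty}M_{-1}\cdots M_{-n}\cdot0\ \in D$$

*exists uniformly in $\mathbf M\in\mathcal K^{\mathbb Z}$. It satisfies $w(\sigma\mathbf M)=M_0w(\mathbf M)$. For every stationary sequence in $\mathcal K$,*

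$$\Lambda=\mathbb E\log|j(M_0,w(\mathbf M))|.\tag{5}$$

*Proof.* By Earle and Hamilton [EH], holomorphic maps $D\to\kappa D$ contract the Carathéodory–Reiffen metric of $D$ by a uniform factor less than one. This gives the uniform convergence and the invariance.

It also shows that, for each $w'\in\kappa D$, the forward orbits of $w'$ and of $w(\mathbf M)$ approach each other exponentially fast. The function $\log|j(M,\cdot)|$ is Lipschitz on $\kappa\overline D$, uniformly in $M\in\mathcal K$. Hence

$$\log|M_{n-1}\cdots M_0\,\iota(w')|=\sum_{i<n}\log|j(M_i,w(\sigma^i\mathbf M))|+O(1).$$

Finitely many of the vectors $\iota(w')$ span $V$, so (5) follows. ∎

In the situation of Lemma 4, $w$ is continuous in the product topology, and $\Lambda$ is weakly continuous in the law of the sequence. If the $M_n\in\mathcal K$ depend holomorphically on a parameter, then $w$ is holomorphic and $\Lambda$ is harmonic in that parameter.

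Now let $M_n(z)\in SL(V)$ be any stationary sequence that is entire in $z$, with locally uniform bounds. Then $\Lambda(z)$ is subharmonic, being a decreasing limit of subharmonic functions along $n=2^k$. A segment is non-thin at its endpoints [Ra, §3.8]. Therefore

$$\Lambda(t)=\limsup_{y\downarrow0}\Lambda(t+iy)\qquad(t\in\mathbb R).\tag{6}$$

### 3.2. The invariance principle

We use the following theorem of Ledrappier [Le]; see also [Vi, AV].

**Invariance principle.** *Let $T$ be an automorphism of a Lebesgue probability space $(Y,\nu)$. Let $\mathcal B$ be a $\sigma$-algebra such that $T^{-1}\mathcal B\subset\mathcal B$ and the $T^n\mathcal B$ generate, mod $0$. Let $B:Y\to SL(V)$ be $\mathcal B$-measurable, with $\log\|B\|$ integrable and all Lyapunov exponents zero. Let $m$ be a probability measure on $Y\times\mathbb P(V)$ that projects to $\nu$ and is invariant under $(y,v)\mapsto(Ty,B(y)v)$. Then the disintegration $y\mapsto m_y$ is $\mathcal B$-measurable mod $0$.*

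## 4. Proof of Theorem A

By Theorem B, statements 2 and 3 fail when $\pi_1(G)$ is finite. It remains to prove them when $\pi_1(G)$ is infinite.

Suppose that $L$ vanishes on an open neighborhood $U$ of a cocycle $A$. Fix a small $\delta>0$ such that $e^{tZ}A\in U$ for all real $|t|\le\delta$. Put

$$\Omega=\{z:|z|<\delta,\ \operatorname{Im}z>0\},\qquad z_0=i\delta/2 .$$

Let $\Gamma$ be the open semicircle in $\partial\Omega$, and let $\omega$ be the harmonic measure of $\Omega$ at $z_0$.

Let $\mathbb B$ be the closed unit ball of $\mathfrak g$. Let $T=f\times\sigma$ act on $X\times\mathbb B^{\mathbb Z}$, and define

$$M_{z,s}(x,\mathbf b)=e^{zZ}\,e^{s(\delta^2-z^2)b_0}\,A(x).$$

For a $T$-invariant probability measure $\nu$, let $\Lambda_\nu(z,s)$ be the exponent of this cocycle.

**Step 1: a regularized exponent.** If $\delta$ is small, then

$$M_{z,s}D\subset e^{-\operatorname{Im}z/2}D$$

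in each of the following two cases.

- *$s\in[-1,1]$ and $z\in\Omega\cup\Gamma$.* The real part of $s(\delta^2-z^2)$ contributes an element of $G$. The imaginary part has modulus at most $2\delta\operatorname{Im}z$, so (4) applies.
- *$s\in\mathbb C$, $|s|<2$, and $z\in\Gamma\cup\{z_0\}$.* Here $|\delta^2-z^2|\le3\delta\operatorname{Im}z$, so (4) applies directly.

Define

$$\Psi_\nu(s)=\Lambda_\nu(z_0,s)-\int_\Gamma\Lambda_\nu(z,s)\,d\omega(z).$$

By the second case, Lemma 4 and bounded convergence, $\Psi_\nu(s)$ is harmonic in $|s|<2$ and weakly continuous in $\nu$.

By the first case, for $s\in[-1,1]$ the function $\Lambda_\nu(\cdot,s)$ is bounded and harmonic in $\Omega$, and continuous up to $\Gamma$. Its vertical limits on the diameter exist almost everywhere and are given by (6). Hence

$$\Psi_\nu(s)=\int_{-\delta}^{\delta}\Lambda_\nu(t,s)\,d\omega(t)\qquad(s\in[-1,1]).\tag{7}$$

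**Step 2: measurable perturbations.** For a Borel map $b:X\to\mathbb B$, let $\nu_b$ be the image of $\mu$ under $x\mapsto(x,(b(f^nx))_n)$.

Suppose first that $b$ is Lipschitz, or smooth in the manifold case. For small real $s$, all the cocycles $e^{tZ}e^{s(\delta^2-t^2)b}A$ with $|t|\le\delta$ lie in $U$. So $\Psi_{\nu_b}(s)=0$ by (7). Since $\Psi_{\nu_b}$ is real analytic, $\Psi_{\nu_b}(1)=0$.

Every Borel map $X\to\mathbb B$ is an almost everywhere limit of such maps. By continuity in $\nu$, we get $\Psi_{\nu_b}(1)=0$ for every Borel $b$.

**Step 3: independent noise.** Let $\nu_*$ be the product of $\mu$ with the law of an i.i.d. sequence uniformly distributed in $\mathbb B$. We claim that $\nu_*$ is a weak limit of measures $\nu_b$.

Take finite Borel partitions of $X$ with diameters tending to zero. Define a random map $b^{(k)}$ by giving independent uniform values to the atoms of the $k$-th partition. Let $F$ be a continuous function of $x$ and of $b_{-N},\dots,b_N$.

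Since $\mu$ has no atoms, for almost every pair $(x,y)$ the points $f^nx,f^ny$ with $|n|\le N$ are all distinct. For large $k$ they lie in distinct atoms. So the mean of $\int F\,d\nu_{b^{(k)}}$ tends to $\int F\,d\nu_*$, and its variance tends to zero. This proves the claim.

Thus $\Psi_{\nu_*}(1)=0$. By (7), there is $t\in(-\delta,\delta)$ with $\Lambda_{\nu_*}(t,1)=0$.

**Step 4: the contradiction.** Take a probability measure $m$ on $X\times\mathbb B^{\mathbb Z}\times\mathbb P(V)$ that projects to $\nu_*$ and is invariant under the cocycle $M_{t,1}$. Apply the invariance principle to $T$ and to $T^{-1}$. The disintegration of $m$ is then a function of $(x,(b_n)_{n\ge0})$, and also a function of $(x,(b_n)_{n<0})$. By independence, it depends on $x$ alone.

With $c=\delta^2-t^2>0$, we obtain

$$\big(e^{tZ}e^{cb}A(x)\big)_*m_x=m_{fx}\qquad\text{for almost every }(x,b)\in X\times\mathbb B .$$

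For a typical $x$, the stabilizer in $G$ of $A(x)_*m_x$ is therefore a closed subgroup of positive Haar measure. So it is all of $G$.

By Furstenberg's lemma [Zi, §3.2], an unbounded subgroup of $SL(V)$ that fixes a probability measure on $\mathbb P(V)$ has a finite-index subgroup that acts reducibly. This is impossible, since $G$ is connected and acts irreducibly. ∎

## 5. Proof of Theorem C

Let $\mathcal C$ be the space of cocycles in the theorem. In the manifold case put $\alpha=\min(r,1)$. A *test map* is a map $X\to\mathfrak g$ that is smooth in the manifold case and locally constant in the subshift case.

Fix $A_0\in\mathcal C$ with $L(A_0)=0$. We show that $A_0$ is a limit of interior points of $\{L>0\}$. This suffices, because a nonempty open set either is contained in $\{L>0\}$ or contains such an $A_0$.

### 5.1. A stable partition

After discarding an invariant null set, there are $\tau>0$ and a measurable partition $\xi$, with conditional measures $\mu_x$, such that:

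- **(S1)** $f(\xi(x))\subset\xi(fx)$.
- **(S2)** $\operatorname{diam}f^n(\xi(x))\le C(x)e^{-\tau n}$ for $n\ge0$, with $C$ finite and measurable.
- **(S3)** $\mu_x$ vanishes on Borel sets of Hausdorff dimension zero.

For a subshift, let $\xi(x)=\{y:y_n=x_n\text{ for all }n\ge0\}$. Then (S1) and (S2) are clear. By the ergodic theorem,

$$-\frac1n\log\mu_x\{y:y_j=x_j\text{ for }-n\le j<0\}\longrightarrow h_\mu(f)>0 .$$

The mass distribution principle then gives (S3).

For a diffeomorphism, Ruelle's inequality for $f^{-1}$ shows that $Df$ has a negative exponent. Take the Ledrappier–Strelcyn partition subordinate to the Pesin stable manifolds ([LS], [LY, Part I, §3]). It satisfies (S1). Almost every atom has a forward image inside a local stable manifold, which gives (S2).

By Ledrappier and Young [LY, Part II, §7], the measures $\mu_x$ have a pointwise dimension $\delta^s$, and $h_\mu(f)\le\delta^s\max_i|\chi_i|$, where the $\chi_i$ are the exponents of $Df$. So $\delta^s>0$, and (S3) follows.

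Positive entropy will be used only through (S1)–(S3).

**Lemma 5.** *For almost every $p$, we have $d(f^np,p)\ge e^{-\tau n/2}$ for all large $n$.*

*Proof.* By (S2), the points of $\xi(x)$ for which this fails lie in infinitely many of the balls with center $f^nx$ and radius $(1+C(x))e^{-\tau n/2}$. The set of points in infinitely many of these balls has Hausdorff dimension zero. Apply (S3). ∎

### 5.2. Holonomies

Choose a measurable map $x\mapsto x^*\in\xi(x)$ that is constant on atoms and takes values in the set of $\mu$-generic points. Put $\varepsilon=\alpha\tau/8$.

Since $\Lambda(A_0)=0$, there is $N$ such that the continuous function

$$\varphi=1+\log\max\big(\|A_0^N\|,\|(A_0^N)^{-1}\|\big)$$

satisfies $\int\varphi\,d\mu<\varepsilon N$. Choose $\eta>0$ such that $\|B^N(y)^{\pm1}\|\le e^{\varphi(x)}$ whenever $d(x,y)<\eta$ and $\|B-A_0\|_\infty<\eta$. Define

$$\mathcal N=\{B\in C^\alpha(X,SL(V)):\|B-A_0\|_\infty<\eta\}.$$

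Note that elements of $\mathcal N$ may have arbitrarily large Hölder norm.

Cut a product into blocks of length $N$, and average over the $N$ possible starting positions. Using (S2), for $B\in\mathcal N$ and $y\in\xi(x)$ we get

$$\log\|B^n(y)^{\pm1}\|\le\frac1N\sum_{i<n}\varphi(f^ix^*)+O(1),$$

where the error is bounded in terms of $C(x^*)$. So there is a finite measurable function $R$, constant on atoms, such that

$$d(f^ny,f^ny')\le R(x)e^{-\tau n},\qquad\|B^n(y)^{\pm1}\|\le R(x)e^{\varepsilon n}\tag{8}$$

for all $B\in\mathcal N$, all $y,y'\in\xi(x)$ and all $n\ge0$.

For such $y,y'$, define the holonomy

$$\begin{aligned}H^B_{y,y'}&=\lim_{n\to\infty}B^n(y')^{-1}B^n(y)\\&=I+\sum_{n\ge0}B^{n+1}(y')^{-1}\big[B(f^ny)-B(f^ny')\big]B^n(y).\end{aligned}\tag{9}$$

By (8), the series converges uniformly when $R(x)$ and $\|B\|_\alpha$ are bounded. So $H^B_{y,y'}\in SL(V)$ is bounded in terms of these two numbers. It is continuous in $B$ for the $C^\alpha$ topology, and holomorphic along holomorphic families. Moreover,

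$$H^B_{y',y''}H^B_{y,y'}=H^B_{y,y''},\qquad H^B_{fy,fy'}B(y)=B(y')H^B_{y,y'}.$$

Put $h^B(x)=H^B_{x,x^*}$.

Let $\mathbb P$ denote either $\mathbb P(V)$ or $\mathbb P(V^*)$, where a matrix $M$ acts on $V^*$ by $\ell\mapsto\ell\circ M^{-1}$. All measures on $X\times\mathbb P$ below are probability measures projecting to $\mu$. Call such a measure $m$ an *$s$-state* for $B$ if $x\mapsto h^B(x)_*m_x$ is constant on the atoms of $\xi$, mod $0$.

**Lemma 6.** *Let $B\in\mathcal N$.*

*(a) If $\Lambda(B)=0$, then every $B$-invariant measure on $X\times\mathbb P$ is an $s$-state.*

*(b) Suppose that $B_n\to B$ in $C^\alpha$, that $m^n$ is an $s$-state for $B_n$, and that $m^n\to m$ weakly. Then $m$ is an $s$-state for $B$.*

*Proof.* (a) For large $c$ let $Y=\{R\le c\}$. Let $Tx=f^{n(x)}x$ be the first return map to $Y$. The set $Y$ is a union of atoms. By (S1), $n(x)$ is constant on atoms, and $T$ maps atoms into atoms. Hence the cocycle

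$$\tilde B(x)=h^B(Tx)\,B^{n(x)}(x)\,h^B(x)^{-1}=H^B_{T(x^*),(Tx)^*}\,B^{n(x)}(x^*)$$

is constant on atoms.

The maps $(h^B)^{\pm1}$ are bounded on $Y$, and $n(x)$ is integrable by Kac's lemma. So $\log\|\tilde B\|$ is integrable, and the exponents of $\tilde B$ vanish.

Each $x\in Y$ lies within $ce^{-\tau n}$ of $T^n((T^{-n}x)^*)$. So the $\sigma$-algebra of $\xi|_Y$ generates under $T$.

If $m$ is $B$-invariant, then the measure with disintegration $h^B(x)_*m_x$ over $Y$ is $\tilde B$-invariant. The invariance principle gives the conclusion on $Y$. Now let $c\to\infty$.

(b) We follow the appendix of [Po]. A measure $m$ is an $s$-state exactly when

$$\int\psi(x)\,\phi\big(h^B(x)v\big)\,dm(x,v)=0$$

for all $\phi\in C(\mathbb P)$ and all bounded measurable $\psi$ with $\mathbb E(\psi\mid\xi)=0$.

The integrands for $B_n$ converge to the integrand for $B$ in $L^1(\mu;C(\mathbb P))$. Continuous functions are dense in this space, and all the measures project to $\mu$. So the identity passes to the limit. ∎

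### 5.3. A criterion for stable positivity

Let $k=\dim V$, and let

$$\lambda=\int\mu_x^{\otimes k}\,d\mu(x).$$

This is the law of $k$ independent points of a random atom.

**Proposition 7.** *Let $A\in\mathcal C$ belong to $\mathcal N$. Suppose that a measurable map $w:X\to\overline D$ satisfies:*

*(i) $A(x)w(x)=w(fx)$ almost everywhere;*

*(ii) $\Lambda(A)=\int\log|j(A(x),w(x))|\,d\mu$;*

*(iii) for $\lambda$-almost every $(x_1,\dots,x_k)$, the vectors $H^A_{x_i,x_1}\iota(w(x_i))$ form a basis of $V$.*

*Then $L>0$ on a neighborhood of $A$ in $\mathcal C$.*

*Proof.* Put $u=\iota\circ w$. By (iii), the vectors $h^A(x_i)u(x_i)$ also form a basis almost surely. Hence, for almost every $x$,

$$\mu_x\{y:h^A(y)u(y)\in W\}=0\qquad\text{for every hyperplane }W\subset V.\tag{10}$$

Suppose that $A_n\to A$ in $\mathcal C$ and $L(A_n)=0$. Choose $A_n$-invariant measures $m^n$ on $X\times\mathbb P(V^*)$, and pass to a weak limit $m$ along a subsequence. Then $m$ is $A$-invariant. By Lemma 6, it is an $s$-state for $A$.

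Define

$$\chi_B(x,[\ell])=\log\frac{|\ell\circ B(x)^{-1}|}{|\ell|}.$$

All exponents of $A_n$ vanish, so $\int\chi_{A_n}\,dm^n=0$. Therefore $\int\chi_A\,dm=0$.

Since $m$ is an $s$-state, (10) and Fubini's theorem show that $\ell(u(x))\ne0$ for $m$-almost every $(x,[\ell])$. So the function

$$\psi(x,[\ell])=\log\frac{|\ell(u(x))|}{|\ell|}$$

is finite almost everywhere. Let $F$ be the skew product defined by $A$ on $X\times\mathbb P(V^*)$. By (i),

$$\psi\circ F-\psi=-\log|j(A,w)|-\chi_A .$$

The right side is bounded, and a bounded coboundary of a finite measurable function has integral zero. By (ii), it follows that $\Lambda(A)=0$.

Now apply Lemma 6(a) to the invariant measure on $X\times\mathbb P(V)$ with disintegration $\delta_{[u(x)]}$. It shows that $[h^A(y)u(y)]$ is almost surely constant on atoms. Since $k\ge2$, this contradicts (10). ∎

### 5.4. Verifying the criterion

Choose $\delta>0$ such that

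$$B_{b,z}=e^{zZ}e^bA_0\in\mathcal N$$

for all complex $|z|\le\delta$ and all $b\in C^\alpha(X,\mathfrak g_{\mathbb C})$ with $\|b\|_\infty\le\delta$. Define $\Omega$ and $z_0=i\delta/2$ as in Section 4, and let

$$\mathcal U=\{b\in C^\alpha(X,\mathfrak g):\|b\|_\infty<\delta\}.$$

For $b\in\mathcal U$ and $z\in\Omega$, the matrices $B_{b,z}(x)$ map $D$ into $e^{-\operatorname{Im}z}D$. So Lemma 4 gives an invariant section $w_{b,z}:X\to D$. For a tuple $\mathbf x=(x_1,\dots,x_k)$ in one atom, define

$$\Delta_{\mathbf x}(b,z)=\det\Big(H^{B_{b,z}}_{x_i,x_1}\,\iota\big(w_{b,z}(x_i)\big)\Big)_{i=1}^k .$$

For fixed $b$, this function is bounded and holomorphic in $z\in\Omega$.

The function $\Delta_{\mathbf x}(\cdot,z_0)$ is continuous on $\mathcal U$. It is also real analytic on the intersection of $\mathcal U$ with each finite-dimensional affine subspace. Indeed, Lemma 4 and (9) still apply after a small complex perturbation of $b$.

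**Step 1. For $\lambda$-almost every $\mathbf x$, there is a test map $b\in\mathcal U$ with $\Delta_{\mathbf x}(b,z_0)\ne0$.**

By (S3), the $x_i$ almost surely lie on distinct non-periodic orbits. Almost surely, each $p_i=f^{-1}x_i$ satisfies Lemma 5. By (8),

$$d(f^nx_l,p_i)\ge d(f^{n+1}p_i,p_i)-R(x_1)e^{-\tau n}.$$

Also $f^nx_l\ne p_i$ for $n\ge0$. So there is $c=c(\mathbf x)>0$ such that

$$d(f^nx_l,p_i)\ge c\,e^{-\tau n/2}\qquad\text{for all }i,l\text{ and all }n\ge0.\tag{11}$$

Let $Y_1,\dots,Y_k\in\mathfrak g$ have norm less than $\delta$. For small $\rho>0$, choose functions $\phi_{\rho,i}:X\to[0,1]$ that are smooth (locally constant for a subshift), equal $1$ at $p_i$, vanish outside the $\rho$-ball about $p_i$, and are $O(1/\rho)$-Lipschitz. Their supports are disjoint, so

$$b_\rho=\sum_i\phi_{\rho,i}Y_i\in\mathcal U .$$

For fixed $n\in\mathbb Z$ and small $\rho$, the value $b_\rho(f^nx_i)$ is $Y_i$ if $n=-1$, and is $0$ otherwise. By the continuity of $w$ in the product topology,

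$$w_{b_\rho,z_0}(x_i)\longrightarrow e^{z_0Z}e^{Y_i}A_0(p_i)\,w_{0,z_0}(p_i)\qquad(\rho\to0).\tag{12}$$

Next we show that the holonomies are unaffected in the limit. Let $n\ge0$. If $b_\rho(f^nx_i)\ne b_\rho(f^nx_1)$, then one of these two points lies within $\rho$ of some $p_l$. In that case $\rho\ge ce^{-\tau n/2}$, by (11). The Lipschitz bound and (8) therefore give

$$|b_\rho(f^nx_i)-b_\rho(f^nx_1)|\le Ce^{-\tau n/2},$$

with $C$ independent of $\rho$ and $n$. So the $n$-th term of (9) for $B_{b_\rho,z_0}$ is $O(e^{2\varepsilon n-\alpha\tau n/2})$, uniformly in $\rho$. This bound is summable. By dominated convergence,

$$H^{B_{b_\rho,z_0}}_{x_i,x_1}\longrightarrow H^{B_{0,z_0}}_{x_i,x_1}\qquad(\rho\to0).\tag{13}$$

The limit in (13) does not depend on $Y_1,\dots,Y_k$. The limit in (12) depends only on $Y_i$. Since $G$ is transitive on $D$, it ranges over a set with nonempty interior as $Y_i$ varies. The image of this set under $\iota$ spans $V$.

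We can therefore choose $Y_1,\dots,Y_k$ successively so that the limiting vectors are linearly independent. Then $\Delta_{\mathbf x}(b_\rho,z_0)\ne0$ for small $\rho$.

**Step 2. There are maps $b\in\mathcal U$, arbitrarily small in the regularity class of $\mathcal C$, with $\Delta_{\mathbf x}(b,z_0)\ne0$ for $\lambda$-almost every $\mathbf x$.**

Choose test maps $\beta_1,\beta_2,\dots$ whose span is $C^\alpha$-dense in the space of test maps. Rescale them so that $\sum\|\beta_n\|_\alpha<\delta$, and so that all the series

$$b_t=\sum_nt_n\beta_n,\qquad t\in[-1,1]^{\mathbb N},$$

converge in the regularity class of $\mathcal C$ and lie in a prescribed neighborhood of zero. Give $t$ the product of the uniform measures.

Fix $\mathbf x$ as in Step 1. By continuity, there is a finite linear combination $b'\in\mathcal U$ of the $\beta_n$ with $\Delta_{\mathbf x}(b',z_0)\ne0$. Take $J$ so large that $b'$ lies in the span of $\beta_1,\dots,\beta_J$, and so that for every $t$ the map

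$$b'+\sum_{n>J}t_n\beta_n$$

lies in $\mathcal U$ and is not a zero of $\Delta_{\mathbf x}(\cdot,z_0)$.

Fix the tail $(t_n)_{n>J}$. Then $\Delta_{\mathbf x}(b_t,z_0)$ is a real analytic function of $(t_1,\dots,t_J)$ on the convex open subset of $\mathbb R^J$ where $b_t\in\mathcal U$. This set contains $[-1,1]^J$, and the function is not identically zero on it. So its zero set has Lebesgue measure zero.

Thus $\Delta_{\mathbf x}(b_t,z_0)\ne0$ for almost every $t$. By Fubini's theorem, almost every $t$ works for $\lambda$-almost every $\mathbf x$.

**Step 3. Passing to real parameters.**

Fix $b$ as in Step 2. By Fatou's theorem and Fubini's theorem, for almost every $\theta\in(-\delta,\delta)$ the limit

$$w_\theta(x)=\lim_{y\downarrow0}w_{b,\theta+iy}(x)\in\overline D$$

exists for almost every $x$. Put $A=e^{\theta Z}e^bA_0\in\mathcal C$. We check the hypotheses of Proposition 7 for $A$ and $w_\theta$.

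Invariance passes to the limit, which gives (i).

By (5) and bounded convergence,

$$\lim_{y\downarrow0}\Lambda(B_{b,\theta+iy})=\int\log|j(A,w_\theta)|\,d\mu .$$

By (6), the left side is $\Lambda(A)$. This gives (ii).

For $\lambda$-almost every $\mathbf x$, the function $\Delta_{\mathbf x}(b,\cdot)$ is bounded, holomorphic and not identically zero on $\Omega$. By the boundary uniqueness theorem of F. and M. Riesz, its vertical limit is nonzero at almost every $\theta$. The holonomies are continuous in $z$ across the real axis. So Fubini's theorem gives (iii) for almost every $\theta$.

By Proposition 7, for almost every $\theta\in(-\delta,\delta)$ the cocycle $e^{\theta Z}e^bA_0$ is an interior point of $\{L>0\}$. Both $b$ and $\theta$ can be taken arbitrarily small. This proves Theorem C. ∎

## References

[Av] A. Avila, *Density of positive Lyapunov exponents for $SL(2,\mathbb R)$-cocycles*, J. Amer. Math. Soc. 24 (2011), 999–1014.

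[ASV] A. Avila, J. Santamaria, M. Viana, *Holonomy invariance: rough regularity and applications to Lyapunov exponents*, Astérisque 358 (2013).

[AV] A. Avila, M. Viana, *Extremal Lyapunov exponents: an invariance principle and applications*, Invent. Math. 181 (2010).

[B+] M. Bessa, J. Bochi, M. Cambrainha, C. Matheus, P. Varandas, D. Xu, *Positivity of the top Lyapunov exponent for cocycles on semisimple Lie groups over hyperbolic bases*, arXiv:1611.10158.

[BG] A. Bouland, T. Giurgică-Tiron, *Efficient universal quantum compilation: an inverse-free Solovay–Kitaev algorithm*, arXiv:2112.02040.

[EH] C. Earle, R. Hamilton, *A fixed point theorem for holomorphic mappings*, Proc. Sympos. Pure Math. 16 (1970).

[He] S. Helgason, *Differential Geometry, Lie Groups, and Symmetric Spaces*, Academic Press, 1978.

[KL] K. Khodjasteh, D. Lidar, *Fault-tolerant quantum dynamical decoupling*, Phys. Rev. Lett. 95 (2005).

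[Ko] S. Kotani, *Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schrödinger operators*, in Stochastic Analysis, North-Holland, 1984.

[Le] F. Ledrappier, *Positivity of the exponent for stationary sequences of matrices*, in Lecture Notes in Math. 1186, Springer, 1986.

[LS] F. Ledrappier, J.-M. Strelcyn, *A proof of the estimation from below in Pesin's entropy formula*, Ergodic Theory Dynam. Systems 2 (1982).

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms, Parts I and II*, Ann. of Math. 122 (1985).

[Po] M. Poletti, *Stably positive Lyapunov exponents for symplectic linear cocycles over partially hyperbolic diffeomorphisms*, arXiv:1605.00044.

[Qu] M. Queffélec, *Substitution Dynamical Systems: Spectral Analysis*, Lecture Notes in Math. 1294, Springer.

[Ra] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

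[Vi] M. Viana, *Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents*, Ann. of Math. 167 (2008), 643–680.

[WXZ] D. Wang, D. Xu, Q. Zhou, *Hyperbolicity for one-frequency analytic quasi-periodic (Hermitian)-symplectic cocycles*, arXiv:2503.15281.

[Wo] J. A. Wolf, *Fine structure of Hermitian symmetric spaces*, in Symmetric Spaces, Dekker, 1972.

[Xu] D. Xu, *Density of positive Lyapunov exponents for symplectic cocycles*, arXiv:1506.05403.

[Zi] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
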